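\documentclass[11pt, letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\srank}{\operatorname{rank}_{\pm}}
\newcommand{\arank}{\operatorname{rank}_{1/3}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\Enc}{\operatorname{Enc}}
\newcommand{\Dec}{\operatorname{Dec}}
\newcommand{\dec}{\operatorname{dec}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\ACz}{\mathrm{AC}^0}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\title{An Optimal Separation of the Polynomial Hierarchy\\ from Unbounded-Error Communication}
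\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{sign-rank} of a matrix with entries in $\{-1,1\}$ is the least rank of a real matrix with the same signs. Its logarithm characterizes unbounded-error communication complexity. We determine how large this complexity can be for a problem of logarithmic cost in the communication polynomial hierarchy. We construct an explicit function on $n+n$ bits that has a protocol of cost $O(\log n)$ with a constant number of alternations, and whose unbounded-error communication complexity is at least $n/2-o(n)$. Both sides of this separation are optimal up to constant factors. The result ends a line of lower bounds that began with the $\Omega(n^{1/3})$ bound of Razborov and Sherstov and reached $\Omega(n^{1-\delta})$ in the work of Sherstov and Wu.

Our function is computed by a polynomial-size constant-depth circuit over parities of the players' inputs. It has sign-rank at least $2^{n/2-o(n)}$, discrepancy $2^{-n/2+o(n)}$, and approximate rank $2^{n-o(n)}$. The last two exponents are the best possible for any function. The main ingredient of the proof is a dual polynomial supported on a Reed--Solomon code whose dimension is almost equal to the pure high degree.
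\end{abstract}

\section{Introduction}

Babai, Frankl, and Simon \cite{BFS} introduced analogues of the standard complexity classes in two-party communication. Two of the most powerful are the polynomial hierarchy $\mathrm{PH}^{cc}$ and the unbounded-error class $\mathrm{UPP}^{cc}$. A protocol of cost $c$ in the polynomial hierarchy is a constant-depth AND-OR formula of size $2^c$, each of whose leaves is an arbitrary Boolean function of one player's input. An unbounded-error protocol is a private-coin protocol that is correct on every input with probability greater than $1/2$. Paturi and Simon \cite{PS} showed that the least cost of such a protocol is the logarithm of the sign-rank, up to an additive constant.

Babai, Frankl, and Simon asked whether unbounded error can simulate alternation. The question remained open until Razborov and Sherstov \cite{RS} exhibited a function on $n+n$ bits with cost $O(\log n)$ in the polynomial hierarchy and unbounded-error complexity $\Omega(n^{1/3})$. Bun and Thaler improved the lower bound to $\tilde\Omega(n^{2/5})$ \cite{BT16} and then to $\tilde\Omega(n^{1/2})$ \cite{BT21}. Sherstov and Wu \cite{SW} obtained $\Omega(n^{1-\delta})$ for every constant $\delta>0$, with a number of alternations that grows as $\delta$ decreases.

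Two related measures have a similar history. The smallest known discrepancy of such a function went from $\exp(-\Omega(n^{1/3}))$ \cite{BVW,pattern} to $\exp(-\Omega(n^{1-\delta}))$ \cite{BT21,SW}. The largest known approximate rank is $\exp(\Omega(n^{1-\delta}))$, which Sherstov \cite{dnf} achieved with DNF formulas. All of these results were proved for $\ACz$ circuits. To our knowledge, they were also the best bounds for the polynomial hierarchy, in which the players may preprocess their inputs. In particular, no single family of cost $O(\log n)$ was known to reach the exponent $n^{1-o(1)}$ for any of the three measures.

\medskip
\noindent\textbf{Our Contributions.}
We obtain a linear exponent for all three measures at once. An \emph{$\ACz\circ\oplus$ circuit} is a constant-depth circuit of AND, OR and NOT gates applied to one layer of parity gates.

\begin{theorem}\label{thm:main}
There is a family of functions $F_n:\{0,1\}^n\times\{0,1\}^n\to\{-1,1\}$ with the following properties.
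\begin{enumerate}
\item $F_n$ is computed by an $\ACz\circ\oplus$ circuit that can be constructed in time $n^{O(1)}$, and in which each parity gate reads the input of only one player. In particular, $F_n$ has cost $O(\log n)$ at a fixed level of $\mathrm{PH}^{cc}$.
\item The sign-rank, discrepancy and approximate rank of $F_n$ satisfy
\[
\srank(F_n)\ge 2^{\frac n2-O(\frac{n}{\log n})},\qquad
\disc(F_n)\le 2^{-\frac n2+O(\frac{n}{\log n})},\qquad
\arank(F_n)\ge 2^{n-O(\frac{n}{\log n})}.
\]
In particular, the unbounded-error communication complexity of $F_n$ is at least $n/2-O(n/\log n)$.
\end{enumerate}
\end{theorem}

The gap of $O(\log n)$ versus $\Omega(n)$ cannot be widened. Every function has a protocol of cost $n+1$. A function of cost $c$ in the polynomial hierarchy has a deterministic protocol of cost $2^c+1$, so a linear lower bound forces $c=\Omega(\log n)$. Furthermore, every $2^n\times 2^n$ sign matrix has approximate rank at most $2^n$ and discrepancy $\Omega(2^{-n/2})$ (see \cite{LS}). Our sign-rank exponent matches the one that Forster \cite{forster} proved for the inner product function. Thus the classical bounds for inner product on these three measures hold, up to a factor $2^{o(n)}$, for a function in $\ACz\circ\oplus$.

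The parity gates are essential to our construction. We do not obtain a linear bound for $\ACz$ circuits without them.

The proof follows the method of dual polynomials \cite{pattern,shizhu,RS}. The earlier $n^{1-\delta}$ bounds repeat a hardness amplification step that brings the degree of a dual polynomial closer to the input length, and each repetition makes the function more complex. We instead shorten the input in a single step. We start from a problem of Minsky--Papert type whose input is a long list of random samples, and we show that the list can be taken to be a Reed--Solomon codeword of very low rate (Section~\ref{sec:rs}). We then make the resulting dual polynomial smooth (Section~\ref{sec:smooth}) and convert it into a matrix with almost no loss (Section~\ref{sec:matrix}).

\section{Preliminaries}

Let $F$ be an $N\times N$ matrix with entries in $\{-1,1\}$. Its \emph{sign-rank} $\srank(F)$ is the least rank of a real matrix $M$ with $F_{ab}M_{ab}>0$ for all $a,b$. Its \emph{approximate rank} $\arank(F)$ is the least rank of a real matrix $M$ with $|F_{ab}-M_{ab}|\le 1/3$ for all $a,b$. Its \emph{discrepancy} is
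\[
\disc(F)=\min_\mu\max_{A,B}\Big|\sum_{a\in A,\,b\in B}\mu(a,b)F_{ab}\Big|,
\]
where $\mu$ ranges over probability distributions on the entries. We write $\|M\|$ for the spectral norm. For real functions on a finite set, $\langle\phi,\psi\rangle=\sum_y\phi(y)\psi(y)$ and $\|\psi\|_1=\sum_y|\psi(y)|$.

Throughout the paper, $\ell$ is a sufficiently large integer, and
\[
d=2^{\ell-2},\qquad \nu=32\ell+7,\qquad q=2^\nu,\qquad \Delta=\ell^5d .
\]
We will eventually take $\ell=\Theta(\log n)$. Let $\Tr:\F_q\to\F_2$ be the trace. Since $\nu$ is odd, $\Tr(1)=1$. We use the following two standard facts.

\begin{fact}[Weil's bound; see {\cite[Theorem 5.38]{LN}}]\label{fact:weil}
If $P\in\F_q[x]$ has odd degree $e$, then $\big|\sum_{j\in\F_q}(-1)^{\Tr P(j)}\big|\le(e-1)\sqrt q$.
\end{fact}

\begin{fact}\label{fact:ac0}
The following have AND-OR-NOT circuits of constant depth that can be constructed in time $2^{O(\ell)}$:
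any function of $O(\ell)$ bits, given its truth table; the parity of $\ell^{O(1)}$ bits; and an \emph{approximate majority} on $4d$ bits, that is, some function that outputs $c\in\{0,1\}$ whenever at least $3d$ of its inputs equal $c$ \cite{ajtai}.
\end{fact}

\subsection{A Dual Criterion for Matrices}

A single dual object certifies all three bounds in Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:criterion}
Let $F$ be an $N\times N$ sign matrix. Suppose that a real matrix $Q$ satisfies $F_{ab}Q_{ab}\ge1$ for all $a,b$, and that $\|Q\|\le\delta N$. Then
\[
\srank(F)\ge 1/\delta,\qquad \disc(F)\le\delta,\qquad \arank(F)\ge 1/(4\delta^2).
\]
\end{proposition}

\begin{proof}
Forster et al.\ \cite{FKLMSS} showed that a real matrix with the same signs as $Q$ has rank at least $N\min_{a,b}|Q_{ab}|/\|Q\|$. This is the first bound. For the second, take $\mu$ proportional to $|Q|$. The sum of $Q$ over a rectangle is at most $N\|Q\|$ in absolute value, while $\sum_{a,b}|Q_{ab}|\ge N^2$. For the third, let $M$ have rank $R$ and approximate $F$ within $1/3$. Its trace norm is at most $\frac43N\sqrt R$, so $\frac23N^2\le\langle M,Q\rangle\le\frac43N\sqrt R\cdot\delta N$.
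\end{proof}

\subsection{Degree on a Reed--Solomon Code}

Let $S_i$ be the space of homogeneous forms of degree $i$ in $\F_q[X,Y]$. We identify a form $z\in S_{16d}$ with the polynomial $z(x,1)$, and abbreviate $z(j,1)$ to $z(j)$.

Let $v$ be an $\F_q$-linear functional on $S_{16d}$. A form $h\in S_i$, where $i\le16d$, \emph{annihilates} $v$ if $v$ vanishes on $h\cdot S_{16d-i}$. The \emph{weight} $|v|$ is the least degree of a nonzero annihilator, and a nonzero annihilator of this degree is \emph{minimal}. For example, a linear combination of the evaluations at $e$ points has weight at most $e$. For a $2\times2$ matrix $g$ over $\F_q$, let $\sigma_g$ denote the substitution $z\mapsto z\circ g$.

The next lemma collects the properties of weight that we need. They follow from Sylvester's classical theory of binary forms, and we prove them in Appendix~\ref{app:weight}.

\begin{lemma}\label{lem:weight}
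The following hold for functionals on $S_{16d}$.
\begin{enumerate}
\item[(a)] $|v+v'|\le|v|+|v'|$. Only $v=0$ has weight $0$, and at most $q^{3e}$ functionals have weight $e\ge1$.
\item[(b)] The bilinear form $(P,P')\mapsto v(PP')$ on $S_{8d}\times S_{8d}$ has rank at least $|v|$.
\item[(c)] If $g\in\GL_2(\F_q)$, then $h$ annihilates $v$ if and only if $\sigma_gh$ annihilates $v\circ\sigma_g^{-1}$.
\item[(d)] Suppose that $u_0,u_1,u_2$ have pairwise coprime minimal annihilators and that $\sum_i|u_i|\le d$. Then $\sum_i|u_i+v|\ge\sum_i|u_i|+|v|$ for every $v$.
\end{enumerate}
\end{lemma}

More generally, let $\cV$ be a direct sum of copies of $S_{16d}$ and copies of $\F_q$. The weight of a functional $u\in\cV^*$ is the sum of the weights of its components, where a nonzero functional on $\F_q$ has weight $1$. The characters of $\cV$ are $\chi_u(y)=(-1)^{\Tr u(y)}$, and every $p:\cV\to\R$ has a Fourier expansion $p=\sum_u\hat p(u)\chi_u$. We say that $p$ has \emph{degree at most $d$} if $\hat p(u)=0$ whenever $|u|>d$. We say that $\psi$ has \emph{pure high degree $d$} if $\hat\psi(u)=0$ whenever $|u|\le d$. A \emph{dual polynomial} for $f:\cV\to\{-1,1\}$ is a nonzero function $\psi$ of pure high degree $d$ such that $f(y)\psi(y)\ge0$ for all $y$.

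\section{A Dual Polynomial on a Reed--Solomon Code}\label{sec:rs}

In this section we define an integer $k=O(\ell^4)$ and a function $f_0$ on the space
\[
\cW=(S_{16d})^k .
\]
An element of $\cW$ is described by only $O(\Delta)$ bits. The function $f_0(z)$ is an AND of ORs of tests, and each test reads a single evaluation $z(j)\in\F_q^k$. Its definition appears in Section~\ref{sec:rsproof}.

\begin{theorem}\label{thm:rs}
There is a function $\psi:\cW\to\R$ of pure high degree $d$ such that $\|\psi\|_1=1$ and $f_0(z)\psi(z)\ge0$ for all $z\in\cW$.
\end{theorem}

\subsection{Proof Outline}

The argument of Minsky and Papert \cite{MP} can be phrased in terms of samples. A hidden integer $s\in\{0,\dots,4d-1\}$ determines a distribution in which each label $b$ occurs with probability proportional to $(s-b)^2$, with the remaining mass on blank outcomes. Given enough samples, an AND of ORs determines the parity of $s$, because an odd label is missing exactly when $s$ is odd. On the other hand, the expectation of any function of $d$ samples is a polynomial in $s$ of degree at most $2d$. A finite difference in $s$ therefore gives a dual polynomial.

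The difficulty is that far more than $d$ samples are needed. It would suffice for them to be $d$-wise independent, which takes little randomness. However, the input cannot simply consist of $s$ and a random seed. We need a short description from which every sample can be read, and in which $d$ readings reveal no more than $d$ samples do.

Suppose that a sample were the value of a constant-degree polynomial map over $\F_q$ at a random point. Substituting random polynomials of degree less than $d$ for the variables would give a tuple of polynomials of degree $O(d)$, and its evaluations would be $d$-wise independent samples. We construct such a map in two steps. We first give a cubic sampler over $\F_2$. We then move it to $\F_q$ by representing bits as traces, and we encode the field elements so that their distribution depends on $s$ only through the sampler's output.

\subsection{A Cubic Sampler over $\F_2$}

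We identify the integers in $\{0,\dots,4d-1\}$ with their $\ell$-bit expansions, and we call a function of $s$ \emph{quadratic} if it agrees on these integers with a real polynomial of degree at most $2$.

For $\ell$-bit integers $v$ and $s$, the truth value of $v<s$ is the last bit $c_\ell$ of the sequence
\[
c_0=0,\qquad c_{i+1}=\operatorname{MAJ}(1+v_i,\,s_i,\,c_i)\quad(0\le i<\ell),
\]
where bits are numbered from the least significant one. These equations have degree $2$ over $\F_2$. Take them together with the corresponding equations for $v<b$, in unknowns $c'_1,\dots,c'_\ell$, and the equation $c_\ell+c'_\ell=1$. For fixed $s$ and $b$, this system of $2\ell+1$ equations in the $3\ell$ unknowns $(v,c,c')$ has exactly $|s-b|$ solutions. Two disjoint copies of the system give a map $E(s,b,w)\in\F_2^{4\ell+2}$, of degree $2$ in the bits of $s$, $b$ and $w\in\F_2^{6\ell}$, such that
\begin{equation}\label{eq:count}
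\#\{w:E(s,b,w)=0\}=(s-b)^2 .
\end{equation}

Identify $\F_2^{4\ell+2}$ linearly with the field $\mathbb K$ of the same size. Let $m=15\ell+4$, and write $\xi\in\F_2^m$ as $\xi=(b,w,\rho,\rho')$ with $\rho,\rho'\in\mathbb K$. Define
\[
\Gamma(s,\xi)=\big(b,\ \rho\cdot E(s,b,w),\ \rho\cdot\rho'\big).
\]
Each of the $O(\ell)$ output bits of $\Gamma$ has degree at most $3$ in the bits of $(s,\xi)$.

\begin{lemma}\label{lem:sampler}
For uniformly random $\xi$, the probability of each value of $\Gamma(s,\xi)$ is a quadratic function of $s$. Moreover, $(b,0,1)$ is in the image of $\Gamma(s,\cdot)$ if and only if $b\ne s$.
\end{lemma}

\begin{proof}
The distribution of $(\rho e,\rho\rho')$ is the same for every nonzero $e\in\mathbb K$. It is $(0,0)$ with probability $1/|\mathbb K|$, and is otherwise uniform on $(\mathbb K\setminus\{0\})\times\mathbb K$. By (\ref{eq:count}), the distribution of $\Gamma(s,\xi)$ conditioned on $b$ is therefore a mixture of two distributions that do not depend on $s$, with weights $2^{-6\ell}(s-b)^2$ and $1-2^{-6\ell}(s-b)^2$.

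If the output is $(b,0,1)$, then $\rho\neq0$, so $E(s,b,w)=0$ and $b\ne s$. Conversely, if $b\ne s$, take a solution $w$ and $\rho=\rho'=1$.
\end{proof}

We next split $\Gamma$ into pieces of constant size, using the randomized encodings of Ishai and Kushilevitz \cite{IK} and Applebaum, Ishai, and Kushilevitz \cite{AIK}. Such encodings were applied to locally indistinguishable distributions by Bogdanov et al.\ \cite{BDFIKS}.

Write each output bit of $\Gamma$ as a sum of $O(\ell^3)$ terms $x_1x_2x_3$, where each factor is $1$, a bit of $s$, or a bit of $\xi$. Let $\cT$ index the terms of all output bits, so that $|\cT|=O(\ell^4)$. Arrange the terms of each output bit in a cycle, and let $t^+$ be the successor of $t$. For $\lambda\in\F_2^{\cT}$ and a term $t$ with factors $x_1,x_2,x_3$, set
\[
M_t(s,\xi,\lambda)=\begin{pmatrix}x_1&0&\lambda_t+\lambda_{t^+}\\ 1&x_2&0\\ 0&1&x_3\end{pmatrix},
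\qquad\text{so that}\qquad \det M_t=x_1x_2x_3+\lambda_t+\lambda_{t^+}.
\]
We record three properties of these matrices.
\begin{enumerate}
\item[(M1)] The sum of $\det M_t$ over the terms of an output bit equals that bit of $\Gamma(s,\xi)$.
\item[(M2)] For uniformly random $(\xi,\lambda)$, the probability of each value of $(\det M_t)_{t\in\cT}$ is a quadratic function of $s$. Indeed, for fixed $\xi$ this vector is uniform subject to (M1), so Lemma~\ref{lem:sampler} applies.
\item[(M3)] $M_t(s,\xi,\lambda)=C_t(s)+L_t(\xi,\lambda)$, where $C_t(s)\in\F_2^{3\times3}$, and $L_t$ is a matrix of linear forms over $\F_2$ that does not depend on $s$.
\end{enumerate}

\subsection{Moving the Sampler to a Large Field}

A functional of small weight can involve derivatives, as well as points in extension fields. We therefore work over an arbitrary finite commutative local $\F_2$-algebra $A$. Let $\tau:A\to\F_2$ be reduction to the residue field followed by the trace. This map is $\F_2$-linear and surjective. For $A=\F_q$ it equals $\Tr$.

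The additive map $w\mapsto w^2+w$ on $A$ has kernel $\{0,1\}$, because one of $w$ and $w+1$ is a unit. Its image lies in $\ker\tau$, and both sets have index $2$. Hence
\begin{equation}\label{eq:AS}
w^2+w\ \text{ is uniform on }\ker\tau\ \text{ when $w$ is uniform on $A$.}
\end{equation}

We apply $\tau$ to vectors and matrices entrywise. Let $U^{(2)}$ denote the entrywise square of a matrix $U$. In characteristic two, $(UU')^{(2)}=U^{(2)}U'^{(2)}$. For $3\times3$ matrices $U,Z,U'$ over $A$, where $U$ and $U'$ are upper unitriangular, define
\[
\Enc(U,Z,U')=\big(U^{(2)}U^{-1},\ \ UZU',\ \ U'^{-1}U'^{(2)}\big).
\]
The first and third matrices are unitriangular, so we regard the output as an element of $A^{15}$. Its coordinates are polynomials over $\F_2$ of degree at most $4$ in the entries of $U,Z,U'$. The map $U\mapsto U^{(2)}U^{-1}$ is the Lang map \cite{lang}. We use it because it determines $U$ only up to a factor defined over $\F_2$.

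Let $\mathcal H$ be the set of $M\in\F_2^{3\times3}$ with $M_{21}=M_{32}=1$ and $M_{31}=0$. It contains every $M_t(s,\xi,\lambda)$.

\begin{lemma}\label{lem:gadget}
\begin{enumerate}
\item[(a)] Let $M\in\mathcal H$. Choose $U,Z,U'$ independently and uniformly subject to $\tau(Z)=M$. The distribution of $\Enc(U,Z,U')$ depends on $M$ only through $\det M$.
\item[(b)] There is a function $\dec:\F_q^{15}\to\F_2$ such that $\dec(\Enc(U,Z,U'))=\det\tau(Z)$ whenever $A=\F_q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By adding lower rows to higher rows, we can clear the entries of $M$ above the two subdiagonal ones. By adding the first two columns to the third, we can then clear the entries $(2,3)$ and $(3,3)$. The remaining entry $(1,3)$ equals $\det M$. Thus any two matrices $M,M'\in\mathcal H$ with the same determinant satisfy $M'=GMG'$ for some upper unitriangular $G,G'$ over $\F_2$. The map
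\[
(U,Z,U')\mapsto(UG^{-1},\,GZG',\,G'^{-1}U')
\]
is a bijection from the triples with $\tau(Z)=M$ to those with $\tau(Z)=M'$. It preserves $\Enc$, since $G^{(2)}=G$ and $G'^{(2)}=G'$.

(b) Suppose that $\Enc(U,Z,U')=\Enc(U_1,Z_1,U_1')$. Put $G=U_1^{-1}U$ and $G'=U'U_1'^{-1}$. Equality of the first and third components gives $G^{(2)}=G$ and $G'^{(2)}=G'$, so $G$ and $G'$ are unitriangular matrices over $\F_2$. Equality of the second components gives $Z_1=GZG'$. Hence $\tau(Z_1)=G\tau(Z)G'$ has the same determinant as $\tau(Z)$. This defines $\dec$ on the image of $\Enc$, and we set it to $0$ elsewhere.
\end{proof}

A \emph{seed} over a commutative $\F_2$-algebra $A$ consists of $\xi\in A^m$ and $\lambda\in A^{\cT}$, together with a matrix $W_t\in A^{3\times3}$ and upper unitriangular matrices $U_t,U'_t$ for each $t\in\cT$. Let $k=15|\cT|$. Define a map $\Phi_s$ from seeds to $A^k$ by
\[
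\Phi_s=\big(\Enc(U_t,Z_t,U_t')\big)_{t\in\cT},\qquad\text{where}\quad Z_t=C_t(s)+L_t(\xi,\lambda)+W_t^{(2)}+W_t .
\]
The coordinates of $\Phi_s$ are polynomials over $\F_2$ of degree at most $4$ in the free entries of the seed. Define $\Dec$ on $\F_q^k$ by applying $\dec$ to each block and adding the results over the terms of each output bit of $\Gamma$.

\begin{lemma}\label{lem:phi}
\begin{enumerate}
\item[(a)] For a uniformly random seed over a finite commutative local $\F_2$-algebra, the probability of each value of $\Phi_s$ is a quadratic function of $s$.
\item[(b)] For every seed over $\F_q$, we have $\Dec(\Phi_s)=\Gamma(s,\Tr\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition on $(\xi,\lambda)$. By (\ref{eq:AS}), the matrices $Z_t$ are independent, and $Z_t$ is uniform subject to
\[
\tau(Z_t)=\tau(1)\,C_t(s)+L_t(\tau\xi,\tau\lambda).
\]
If $\tau(1)=0$, the distribution of $\Phi_s$ does not depend on $s$. If $\tau(1)=1$, then $\tau(Z_t)=M_t(s,\tau\xi,\tau\lambda)$ by (M3). By Lemma~\ref{lem:gadget}(a), the conditional distribution of $\Phi_s$ is then determined by the vector $(\det M_t(s,\tau\xi,\tau\lambda))_{t}$. Since $(\tau\xi,\tau\lambda)$ is a uniformly random string of bits, part (a) follows from (M2).

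Over $\F_q$ we have $\tau(1)=1$, so part (b) follows from Lemma~\ref{lem:gadget}(b) and (M1).
\end{proof}

\subsection{Proof of Theorem \ref{thm:rs}}\label{sec:rsproof}

Define $f_0:\cW\to\{-1,1\}$ by
\begin{equation}\label{eq:f0}
f_0(z)=1\quad\Longleftrightarrow\quad\bigwedge_{\substack{0\le b<4d\\ b\text{ odd}}}\ \bigvee_{j\in\F_q}\big[\Dec(z(j))=(b,0,1)\big].
\end{equation}
Choose a seed over $\F_q[x]$ as follows. Let every free entry be an independent uniformly random polynomial of degree less than $d$. Then add $x^{d+2i-1}$ to $\xi_i$ for $i=1,\dots,m$. Since $2m\le d$, all entries have degree at most $2d$, so the coordinates of $\Phi_s$ have degree at most $8d$. Let $\mu_s$ be the resulting distribution of $\Phi_s\in\cW$, and define
\[
\psi=2^{-(4d-1)}\sum_{s=0}^{4d-1}(-1)^s\binom{4d-1}{s}\mu_s .
\]
It suffices to show that
\begin{gather}
f_0(z)=(-1)^s\quad\text{for every $z$ in the support of $\mu_s$,}\label{eq:sign}\\
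\langle\psi,\chi_v\rangle=0\quad\text{for every $v\in\cW^*$ with $|v|\le d$.}\label{eq:phd}
\end{gather}
Indeed, (\ref{eq:sign}) shows that $f_0\psi$ is a convex combination of the $\mu_s$. It is therefore nonnegative, and $\|\psi\|_1=1$.

\begin{proof}[Proof of (\ref{eq:sign})]
Fix any outcome of the seed. The polynomials $\xi_1,\dots,\xi_m$ have distinct odd degrees, so every nonempty sum of them has odd degree at most $2d$. By Fact~\ref{fact:weil}, for each $c\in\F_2^m$,
\[
\#\{j\in\F_q:\Tr\xi(j)=c\}=2^{-m}\sum_{I\subseteq\{1,\dots,m\}}\ \sum_{j\in\F_q}(-1)^{\sum_{i\in I}(\Tr\xi_i(j)+c_i)}\ \ge\ 2^{-m}q-2d\sqrt q .
\]
This is positive, because $\sqrt q>2^{16\ell+3}=2^{m+1}d$. Evaluation at $j$ commutes with $\Phi_s$. By Lemma~\ref{lem:phi}(b), the values $\Dec(z(j))$ for $j\in\F_q$ therefore make up exactly the image of $\Gamma(s,\cdot)$. By Lemma~\ref{lem:sampler}, they include $(b,0,1)$ if and only if $b\ne s$. Hence $f_0(z)=1$ if and only if $s$ is even.
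\end{proof}

\begin{proof}[Proof of (\ref{eq:phd})]
Let $h$ be the product of minimal annihilators of the $k$ components of $v$. Then $\deg h\le d$, and $h$ annihilates every component. Put $h_0(x)=h(x,1)$. A polynomial of degree at most $8d$, viewed as a form in $S_{16d}$, is divisible by $Y^{8d}$. If the polynomial is divisible by $h_0$, then the form is consequently divisible by $h$. Thus, on tuples $z$ of degree at most $8d$, the value $\chi_v(z)$ depends only on $z\bmod h_0$.

The ring $\F_q[x]/(h_0)$ is a product of at most $d$ finite local $\F_2$-algebras. Since $\deg h_0\le d$, the reductions of our random seed to these algebras are independent and uniform. Reduction commutes with $\Phi_s$. By Lemma~\ref{lem:phi}(a), the probability under $\mu_s$ of each value of $z\bmod h_0$ is a product of at most $d$ quadratic functions of $s$. It follows that $\langle\mu_s,\chi_v\rangle$ agrees with a polynomial in $s$ of degree at most $2d$. Its finite difference of order $4d-1>2d$ vanishes, which is (\ref{eq:phd}).
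\end{proof}

This completes the proof of Theorem~\ref{thm:rs}.

\section{A Smooth Dual Polynomial}\label{sec:smooth}

Proposition~\ref{prop:criterion} requires a dual object that is bounded away from zero. Razborov and Sherstov \cite{RS} introduced such \emph{smooth} dual polynomials, and obtained them by bounding low-degree polynomials in terms of their values on a small set. We follow the same plan. The function $\psi$ is supported on highly structured codewords, so we first enlarge the domain. The new function applies $f_0$ to a sum of three codewords, two of which are moved by substitutions that the input specifies.

Let $m_0=32\nu d$ and
\[
\cV=\cW^3\times\F_q^{m_0},\qquad\text{so that}\quad|\cV|=2^{O(\Delta)}.
\]
Split $\pi\in\F_q^{m_0}$ into $8\nu$ blocks of length $4d$. Take the trace of every coordinate, and apply the approximate majority of Fact~\ref{fact:ac0} to each block. Read the resulting $8\nu$ bits as a pair $g_1(\pi),g_2(\pi)$ of $2\times2$ matrices over $\F_q$. For $y=(y_0,y_1,y_2,\pi)\in\cV$, define
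\begin{equation}\label{eq:f}
z_y=y_0+\sigma_{g_1(\pi)}y_1+\sigma_{g_2(\pi)}y_2,\qquad f(y)=f_0(z_y).
\end{equation}
Here the substitutions act on each of the $k$ components.

\begin{theorem}\label{thm:smooth}
There is a function $\Psi:\cV\to\R$ of pure high degree $d$ such that $\|\Psi\|_1\le2^{O(\Delta)}$ and $f(y)\Psi(y)\ge1$ for all $y\in\cV$.
\end{theorem}

\subsection{An Interpolation Lemma}

Fix $z^*\in\cW$ with $|\psi(z^*)|\ge1/|\cW|$, and let $\cG=\{y\in\cV:z_y=z^*\}$.

\begin{lemma}\label{lem:interp}
If $p:\cV\to\R$ has degree at most $d$, then $\max_{\cV}|p|\le2^{O(\Delta)}\max_{\cG}|p|$.
\end{lemma}

\begin{proof}
Let $\eta=\max_\cG|p|$. For a pair $g=(g_1,g_2)$ of invertible matrices, let $g_0$ be the identity and put
\[
\Lambda_g=\Big\{(y_0,y_1,y_2)\in\cW^3:\ \sum_{i=0}^2\sigma_{g_i}y_i=z^*\Big\}.
\]

\emph{Step 1: removing the constraint on $\pi$.}
We claim that
\begin{equation}\label{eq:ball}
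|p(\mathbf y,\pi)|\le3^{m_0}\eta\qquad\text{for all $g$, all $\mathbf y\in\Lambda_g$, and all $\pi\in\F_q^{m_0}$.}
\end{equation}
Let $\pi^g\in\{0,1\}^{m_0}$ repeat each bit of $g$ exactly $4d$ times. Every $\pi'$ within Hamming distance $d$ of $\pi^g$ decodes to $g$, so $(\mathbf y,\pi')\in\cG$. For $J\subseteq\{1,\dots,m_0\}$, let $\varphi(J)$ be the value of $p(\mathbf y,\cdot)$ at the point that agrees with $\pi$ on $J$ and with $\pi^g$ elsewhere. Then $\varphi$ is a multilinear polynomial of degree at most $d$ in the indicator vector of $J$, and $|\varphi(J)|\le\eta$ whenever $|J|\le d$. By M\"obius inversion, the coefficient of the monomial indexed by $I$ is at most $2^{|I|}\eta$ in absolute value. Summing over $I$ gives (\ref{eq:ball}).

\emph{Step 2: choosing a Fourier coefficient and a pair $g$.}
Fix $\pi$, and let $P=p(\cdot,\pi)$. This function on $\cW^3$ has degree at most $d$, and we may assume that it is nonzero. Let $K=8kq^3$, and choose $u=(u_0,u_1,u_2)$ to maximize $|\hat P(u)|K^{|u|}$. Then $|u|\le d$.

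Let $h_i$ be the product of minimal annihilators of the $k$ components of $u_i$. The forms $h_0,h_1,h_2$ have at most $d$ zeros in total on the projective line over $\overline{\F}_q$. Every orbit of $\GL_2(\F_q)$ on this line has at least $q$ points. If $g_1,g_2$ are independent and uniform, the probability that two of the forms $\sigma_{g_i}h_i$ share a zero is therefore at most $d^2/q<1$. Fix $g$ for which these three forms are pairwise coprime.

For $v\in\cW^*$, write $v^g=(v\circ\sigma_{g_0},\,v\circ\sigma_{g_1},\,v\circ\sigma_{g_2})$. Applying Lemma~\ref{lem:weight}(c) and (d) in each of the $k$ components gives
\[
|u+v^g|=\sum_{i=0}^2\big|u_i\circ\sigma_{g_i}^{-1}+v\big|\ \ge\ |u|+|v| .
\]
By the choice of $u$, it follows that $|\hat P(u+v^g)|\le K^{-|v|}|\hat P(u)|$.

\emph{Step 3: averaging over $\Lambda_g$.}
The functionals that are constant on the affine space $\Lambda_g$ are exactly the $v^g$. Hence the average of $P\chi_u$ over $\Lambda_g$ equals $\sum_v\chi_v(z^*)\hat P(u+v^g)$. By Lemma~\ref{lem:weight}(a),
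\[
\sum_{v\ne0}K^{-|v|}\le\Big(1+\sum_{e\ge1}(8k)^{-e}\Big)^k-1\le\Big(1+\frac1{4k}\Big)^k-1<\frac12 .
\]
The average is therefore at least $|\hat P(u)|/2$ in absolute value, and (\ref{eq:ball}) gives $|\hat P(u)|\le2\cdot3^{m_0}\eta$. Every Fourier coefficient of $P$ is at most $K^d|\hat P(u)|$ in absolute value. Thus $\max|P|\le2\,|\cW|^3K^d\,3^{m_0}\eta=2^{O(\Delta)}\eta$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm:smooth}}

We first place a copy of $\psi$ through each point $y\in\cG$. Let $\psi_y(y')=\psi(z_{y'})$ if $y'$ agrees with $y$ in the components $(y_1,y_2,\pi)$, and let $\psi_y(y')=0$ otherwise. On this slice, $z_{y'}$ is a fixed translate of $y'_0$. So on the slice every character $\chi_u(y')$ is a constant multiple of $\chi_{u_0}(z_{y'})$, where $|u_0|\le|u|$. By Theorem~\ref{thm:rs}, $\psi_y$ has pure high degree $d$, and
\[
\|\psi_y\|_1=1,\qquad f\psi_y\ge0,\qquad f(y)\psi_y(y)\ge1/|\cW| .
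\]

Next, Lemma~\ref{lem:interp} shows that $|\langle f,p\rangle|\le2^{O(\Delta)}\max_\cG|p|$ for every $p$ of degree at most $d$. By linear programming duality (equivalently, the Hahn--Banach theorem), there is a function $\zeta$ supported on $\cG$ such that $\|\zeta\|_1\le2^{O(\Delta)}$ and $\langle\zeta,p\rangle=\langle f,p\rangle$ for all such $p$. In other words, $f-\zeta$ has pure high degree $d$. Define
\[
\Psi=f-\zeta+|\cW|\sum_{y\in\cG}|\zeta(y)|\,\psi_y .
\]
This function has pure high degree $d$, and $\|\Psi\|_1\le|\cV|+(1+|\cW|)\|\zeta\|_1=2^{O(\Delta)}$. At every $y\in\cV$, we have $f(y)\Psi(y)\ge1-|\zeta(y)|+|\zeta(y)|=1$. \qed

\section{From Dual Polynomials to Matrices}\label{sec:matrix}

The usual way to turn a dual polynomial into a dual matrix is to compose it with a two-party gadget under which characters of high weight have small spectral norm \cite{pattern,shizhu}. Our gadget is based on polynomial multiplication. It suits the present setting because the value of a product at a point is determined by one value from each player.

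\subsection{A Bilinear Gadget of Nearly Full Rank}

Let $\cU=(S_{8d})^{3k}\times\F_q^{m_0}$, and identify $\cU$ with $\F_q^D$, where $D=O(\ell^4d)$. Let $\beta_0:\cU\times\cU\to\cV$ be componentwise multiplication. For $u\in\cV^*$, let $H_u$ be the $D\times D$ matrix of the bilinear form $u\circ\beta_0$. This matrix is block diagonal, so Lemma~\ref{lem:weight}(b) gives
\begin{equation}\label{eq:rankH}
\rank H_u\ge|u| .
\end{equation}
When $|u|>d$, this guarantees only a $1/\ell^{O(1)}$ fraction of full rank. We raise the fraction to $1-o(1)$ with the subspace designs of Guruswami and Kopparty, applied on both sides as in the rank condensers of Forbes and Guruswami \cite{FG}. Appendix~\ref{app:design} recalls the short proof of the following lemma.

\begin{lemma}[\cite{GK}]\label{lem:design}
Let $w\le d$, $D<q$ and $rd<q$. There are matrices $B_1,\dots,B_r\in\F_q^{d\times D}$, computable in time $q^{O(1)}$, such that every subspace $\mathcal K\subseteq\F_q^D$ of dimension at most $w$ satisfies
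\[
\sum_{i=1}^r\dim(\mathcal K\cap\ker B_i)\le\frac{wD}{d-w+1}.
\]
\end{lemma}

Fix an integer $r$ with $\ell^7\le r\le2\ell^7$, and let $w=\lceil d(1-1/\ell)\rceil$. The bound in Lemma~\ref{lem:design} is then at most $\ell D$. Alice and Bob receive vectors $\mathbf a=(a_{ij})$ and $\mathbf b=(b_{ij})$, where $a_{ij},b_{ij}\in\F_q^d$ for $1\le i,j\le r$. Define
\[
\beta(\mathbf a,\mathbf b)=\sum_{i,j=1}^r\beta_0\big(B_i^{\mathsf T}a_{ij},\,B_j^{\mathsf T}b_{ij}\big)\in\cV .
\]

\begin{lemma}\label{lem:rank}
If $|u|>d$, then the bilinear form $u\circ\beta$ has rank at least $(1-O(1/\ell))\,r^2d$.
\end{lemma}

\begin{proof}
The form is block diagonal with blocks $B_iH_uB_j^{\mathsf T}$. By (\ref{eq:rankH}), the column space of $H_u$ contains a subspace $\mathcal K$ of dimension $w$. Let $w_i=w-\dim(\mathcal K\cap\ker B_i)$. Then $\rank(B_iH_u)\ge w_i$, and $\sum_iw_i\ge rw-\ell D$.

Choose a subspace $\mathcal K_i$ of dimension $w_i$ in the row space of $B_iH_u$. Then $\rank(B_iH_uB_j^{\mathsf T})\ge w_i-\dim(\mathcal K_i\cap\ker B_j)$. A second application of Lemma~\ref{lem:design} gives
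\[
\sum_{i,j}\rank(B_iH_uB_j^{\mathsf T})\ge\sum_i(rw_i-\ell D)\ge r^2\big(w-2\ell D/r\big).
\]
The lemma follows because $\ell D/r=O(d/\ell^2)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $n$ be sufficiently large. Let $\ell$ be the largest integer with $\ell^{14}\nu d\le n$, and let $r=\lfloor\sqrt{n/(\nu d)}\rfloor$ and $n'=r^2d\nu$. Then
\[
\ell=\Theta(\log n),\qquad \ell^7\le r\le2\ell^7,\qquad (1-2/r)\,n\le n'\le n,\qquad \Delta=O(n/\ell^{10}).
\]
Each player reads the first $n'$ input bits as a vector in $\F_q^{r^2d}$, using a fixed basis of $\F_q$ over $\F_2$, and ignores the remaining bits. Define
\[
F_n(\mathbf a,\mathbf b)=f(\beta(\mathbf a,\mathbf b)).
\]

\begin{proof}[Proof of Part 1]
For each $(i,j)$, the parity gates on Alice's side compute the last $m_0$ coordinates of $B_i^{\mathsf T}a_{ij}\in\cU$, and the values of its $3k$ forms at every point of $\F_q^2$. These are $n^{O(1)}$ bits, and each is an $\F_2$-linear function of $\mathbf a$. The gates on Bob's side do the same for $B_j^{\mathsf T}b_{ij}$. Let $y=(y_0,y_1,y_2,\pi)=\beta(\mathbf a,\mathbf b)$. The rest of the circuit has five stages.
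\begin{enumerate}
\item Compute $\pi$, and the values of $y_0,y_1,y_2$ at every point of $\F_q^2$. Each field element here is a sum of $r^2=\ell^{O(1)}$ products of two field elements that are already available.
\item Compute $g_1(\pi)$ and $g_2(\pi)$, using traces and approximate majorities.
\item For each $j\in\F_q$, apply these two matrices to the point $(j,1)$. Select the corresponding values of $y_1$ and $y_2$ from the first stage, and obtain $z_y(j)$ from (\ref{eq:f}).
\item For each $j\in\F_q$, compute $\Dec(z_y(j))$. Each bit of it is a parity of $O(\ell^3)$ values of $\dec$, and $\dec$ has $15\nu=O(\ell)$ input bits.
\item Evaluate the AND of ORs in (\ref{eq:f0}).
\end{enumerate}
A selection is an OR of ANDs of polynomial size. Every other operation in the first four stages is covered by Fact~\ref{fact:ac0}. The truth table of $\dec$ can be found by enumerating the $q^{15}$ arguments of $\Enc$. Hence the circuit has constant depth and can be constructed in time $n^{O(1)}$. Expanding the part above the parity gates into a formula gives a protocol of cost $O(\log n)$ in the polynomial hierarchy.
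\end{proof}

\begin{proof}[Proof of Part 2]
The ignored bits only duplicate rows and columns, so we may regard $F_n$ as an $N\times N$ matrix with $N=2^{n'}$. Let $\Psi$ be as in Theorem~\ref{thm:smooth}, and put $Q_{\mathbf a\mathbf b}=\Psi(\beta(\mathbf a,\mathbf b))$. Then $F_n(\mathbf a,\mathbf b)\,Q_{\mathbf a\mathbf b}\ge1$ for all $\mathbf a,\mathbf b$. Since $\Psi$ has pure high degree $d$,
\[
Q=\sum_{|u|>d}\hat\Psi(u)\,Q^u,\qquad\text{where}\quad Q^u_{\mathbf a\mathbf b}=(-1)^{\Tr u(\beta(\mathbf a,\mathbf b))}.
\]
Suppose that $u\circ\beta$ has rank $R$. After its rows and columns are permuted, $Q^u$ is the tensor product of a Hadamard matrix of order $q^R$ with an all-ones matrix, so $\|Q^u\|=Nq^{-R/2}$. By Lemma~\ref{lem:rank}, $q^R\ge2^{(1-O(1/\ell))n'}$. Also, each Fourier coefficient of $\Psi$ is at most $\|\Psi\|_1/|\cV|$ in absolute value, so $\sum_u|\hat\Psi(u)|\le\|\Psi\|_1\le2^{O(\Delta)}$. Therefore
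\[
\|Q\|\le N\cdot2^{-n'/2+O(n/\ell)+O(\Delta)}\le N\cdot2^{-n/2+O(n/\log n)} .
\]
Proposition~\ref{prop:criterion} now gives all three bounds.
\end{proof}

\section{Conclusion}

A constant number of alternations and $O(\log n)$ bits of communication suffice to compute a function of linear unbounded-error complexity, whose discrepancy and approximate rank are as extreme as those of any function up to a factor $2^{o(n)}$. Several questions remain.

\begin{itemize}
\item Can the parity gates be removed? An $\ACz$ function of sign-rank $2^{\Omega(n)}$ would also have linear threshold degree and linear approximate degree. Our circuit uses its parity gates to evaluate polynomials of degree $n/\log^{O(1)}n$ at polynomially many points, and we do not know a replacement for this step.
\item What is the lowest level of the hierarchy at which the separation holds? We have not optimized the number of alternations. Is there a function of cost $O(\log n)$ in $\Sigma_2^{cc}$ with unbounded-error complexity $\Omega(n)$?
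\item Our discrepancy bound uses a distribution in which the two inputs may be correlated. How small can the discrepancy of a function of logarithmic cost in $\mathrm{PH}^{cc}$ be under a product distribution?
\end{itemize}

\appendix

\section{Proof of Lemma \ref{lem:weight}}\label{app:weight}

Write $T=16d$. For a functional $v$, let $I_i\subseteq S_i$ be its space of annihilators of degree $i$, and let $H(i)=i+1-\dim I_i$. Then $H(i)$ is the rank of the pairing $(P,P')\mapsto v(PP')$ on $S_i\times S_{T-i}$, so $H(i)=H(T-i)$. In particular $H(T/2+1)\le T/2$, which shows that $|v|\le T/2+1$.

\begin{proof}[Proof of (a)]
If $|v|+|v'|\le T$, the product of minimal annihilators of $v$ and $v'$ annihilates $v+v'$. Otherwise the inequality is trivial. A nonzero constant annihilates only the zero functional. There are fewer than $q^{e+1}$ nonzero forms of degree $e$, and each annihilates exactly $q^e$ functionals.
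\end{proof}

\begin{proof}[Proof of (b)]
Let $e=|v|\ge1$. We must show that $H(T/2)\ge e$. For $i<e$ we have $H(i)=i+1$, which settles the case $e=T/2+1$. Suppose that $e\le T/2$. For $e\le i<T$, the space $I_i$ is nonzero, and $I_{i+1}$ contains $YI_i$. It also contains $Xh\notin YI_i$, where $h\in I_i$ has the largest degree in $X$. Thus $\dim I_{i+1}>\dim I_i$, and $H$ is nonincreasing on $\{e,\dots,T\}$. It follows that $H(T/2)\ge H(T-e+1)=H(e-1)=e$.
\end{proof}

\begin{proof}[Proof of (c)]
The substitution $\sigma_g$ is a degree-preserving ring automorphism, and $(v\circ\sigma_g^{-1})(\sigma_gh\cdot P)=v(h\cdot\sigma_g^{-1}P)$.
\end{proof}

\begin{proof}[Proof of (d)]
We first show that a minimal annihilator $h$ of a functional divides every nonzero annihilator $h'$ of degree at most $T/2$. Let $h$, $h'$ and $c=\gcd(h,h')$ have degrees $e$, $e'$ and $e''$. The subspaces $hS_{T-e}$ and $h'S_{T-e'}$ intersect in the multiples of $hh'/c$. Their sum therefore has dimension
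\[
(T-e+1)+(T-e'+1)-(T-e-e'+e''+1)=T-e''+1,
\]
so it equals $cS_{T-e''}$. Hence $c$ is an annihilator, and minimality gives $h\mid h'$.

If $|v|\ge d$, then part (a) gives $\sum_i|u_i+v|\ge3|v|-d\ge|v|+d$, which suffices. Suppose that $|v|<d$. Let $h_i$, $h_i'$ and $h$ be minimal annihilators of $u_i$, $u_i+v$ and $v$, respectively. Then $h_i'h$ annihilates $u_i$, and $h_i'h_i$ annihilates $v$. Both have degree at most $3d$, so
\[
h_i\mid h_i'h\qquad\text{and}\qquad h\mid h_i'h_i .
\]
Fix an irreducible form, and let $e_i$, $e_i'$ and $e$ be its multiplicities in $h_i$, $h_i'$ and $h$. At most one $e_i$ is nonzero, so we may assume that $e_1=e_2=0$. Then $e_0'\ge e_0-e$ and $e_1',e_2'\ge e$, whence $\sum_ie_i'\ge\sum_ie_i+e$. Multiplying by the degree of the irreducible form and summing over all such forms, up to scalars, proves (d).
\end{proof}

\section{Proof of Lemma \ref{lem:design}}\label{app:design}

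We give the folded Wronskian argument of \cite{GK}. Identify $\F_q^D$ with the polynomials of degree less than $D$, and let $\gamma$ generate $\F_q^*$. Let $B_i$ map a polynomial $P$ to its values at the $d$ points $\gamma^{(i-1)d+j}$, where $0\le j<d$. These $rd$ points are distinct.

Let $\mathcal K$ have dimension $\kappa$, where $1\le\kappa\le w$, and choose a basis $P_1,\dots,P_\kappa$ with distinct degrees. Consider
\[
R(x)=\det\big(P_a(\gamma^jx)\big)_{0\le j<\kappa,\ 1\le a\le\kappa}.
\]
The coefficient of $x^{\sum_a\deg P_a}$ in $R$ is a nonzero multiple of the Vandermonde determinant of the distinct elements $\gamma^{\deg P_a}$. Thus $R$ is a nonzero polynomial of degree at most $wD$. A change of basis multiplies $R$ by a nonzero constant.

Let $e_i=\dim(\mathcal K\cap\ker B_i)$. In a basis that extends a basis of this intersection, $e_i$ columns of the matrix vanish at each of the points $\gamma^{(i-1)d+j}$ with $0\le j\le d-w$. So $R$ vanishes to order at least $e_i$ at each of these points. Counting zeros gives $(d-w+1)\sum_ie_i\le wD$. \qed

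\end{document}
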